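\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\CH}{\mathrm{CH}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\im}{im}

\begin{document}
\title[Theta series and a congruence relation for special cycles]{Theta series, Hecke operators and a congruence relation for special cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

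\begin{abstract}
We prove a congruence relation for Kudla's special cycles on orthogonal Shimura varieties. Modulo an inert prime $p$, the Hecke operator $T(p)$ carries the generating series of the special cycles of middle dimension to the sum of the supersingular components, each weighted by the theta series of a positive definite lattice. There are versions in lower codimension, for split primes and for odd rank. A converse relation gives an explicit formula for the action of $T(p)$ on the theta series of a single lattice, in the case not covered by the classical commutation relations. We also show that, in every degree, $T(p)$ need not preserve the space of cusp forms spanned by definite theta series of given level.
\end{abstract}
\maketitle

\section{Introduction}
Let $L$ be a positive definite even lattice of rank $2k$, level $N$ and character $\chi$. Hecke operators at primes $p\nmid N$ act on its theta series $\vartheta^{(n)}(L)$ of degree $n$ through the commutation relations of Eichler, Andrianov and Yoshida \cite{An,Yo}. One case escapes these relations, namely the operator $T(p)$ when $\chi(p)=-1$ and $n<k$.

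Katsurada and Schulze-Pillot \cite{KS} settled this case for the genus theta series. Its image is a multiple of the holomorphic theta series of an \emph{indefinite} lattice $\tilde L$ of signature $(2k-2,2)$, which they read as an example of Kudla's matching principle \cite{Ku2}. They recorded as an open question whether $T(p)$ preserves the space of cusp forms spanned by the theta series of definite lattices of given level and character. Positive results are known in degree one \cite{Wa}, and for square free level and large weight \cite{BKS}.

We show in Section 3 that the answer is negative in every degree. Definite lattices of the same level therefore cannot supply the missing relation. The purpose of this article is to show that the Shimura variety of $\tilde L$ supplies it, after reduction modulo the odd prime $p$.

Let $X$ be this reduction, $\omega$ its tautological line bundle, and $\Phi^{(n)}$ Kudla's generating series of special cycles of codimension $n$. Each irreducible component $Y$ of the supersingular locus has half the dimension of $X$ and determines a lattice $L_Y$ in the genus of $L$, and every class occurs. We prove that in degree $n=k-1$ the operator $T(p)$ interchanges the two kinds of series:
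\begin{equation}\label{intro}
\Phi^{(n)}\,|\,T(p)=\sum_Y\vartheta^{(n)}(L_Y)\;Y,\qquad\qquad
\vartheta^{(n)}(L_Y)\,|\,T(p)=\deg\bigl(\Phi^{(n)}\cdot Y\bigr).
\end{equation}
Both formulas extend to all $n<k$. In the first one intersects $\Phi^{(n)}$ with the locus of height at least $k-n$ (Theorem \ref{main}), and in the second with a multiple of $\omega^{k-1-n}$ (Theorem \ref{converse}).

The first formula is our main result. Like Kronecker's congruence for the modular equation, it is an equality of cycles at every nonsingular Fourier coefficient. It comes from a closed formula for the multiplicity of a supersingular component in an arbitrary special cycle of this codimension. In Section 7 we extend the relation to all lattices of signature $(m-2,2)$ and all odd primes of good reduction. In Section 8 we deduce that numerical and rational equivalence agree on the span of the cycles in \eqref{intro}, as Beilinson's conjecture over finite fields leads one to expect.

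Such multiplicities were known in dimension at most two, by work of Gross \cite{Gr} for modular curves, of Gross and Keating \cite{GK} for their products, and of Kudla and Rapoport \cite{KR} and Terstiege \cite{Te} for Hilbert modular surfaces. The constant term of our relation is the analogue of the formula of van der Geer and Katsura \cite{GeK} for height strata of K3 surfaces. Our main tool is a formal group modelled on Artin's use of the formal Brauer group \cite{Ar}. We rely throughout on the description of the supersingular locus by Howard and Pappas \cite{HP}. The local computation behind the second formula is of the kind carried out by Li and Zhang \cite{LZ}; what we add there is the identification with $T(p)$.

\section{Preliminaries}
The quadratic form of a lattice is denoted by $Q$, and $(x,y)=Q(x+y)-Q(x)-Q(y)$. A lattice is even if $Q$ is integral on it. We write ${}^pK$ for $K$ with the form $pQ$. Let $L,N,\chi$ be as above, with $k\ge2$, and put $V=L\otimes\Q$ and $d=k-1$. Let $p\nmid N$ be an odd prime with $\chi(p)=-1$. Then $L/pL$ is non-split, that is, of Witt index $d$.

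We index Fourier coefficients of degree $n$ by positive semidefinite lattices $K$ of rank $n$, with coefficient zero if $K$ is not even. The coefficient $r(L,K)$ of $\vartheta^{(n)}(L)$ is the number of representations (linear maps preserving $Q$) $K\to L$. Put $\mu((\Z/p)^j)=(-1)^jp^{j(j-1)/2}$, and $\mu=0$ on all other finite abelian $p$-groups. This is the M\"obius function:
\begin{equation}\label{moebius}
\sum_{K\subseteq M\subseteq M'}\mu(M/K)=0\qquad\text{if $M'/K$ is a nontrivial finite $p$-group.}
\end{equation}
For $\chi(p)=-1$ the formula of Maa\ss\ and Andrianov (\cite[Ex.~4.2.10]{An}, \cite[(4.1)]{KS}) for the action on Fourier coefficients reads
\begin{equation}\label{Tp}
(f|T(p))(K)=\sum_{K\subseteq M\subseteq p^{-1}K}\mu(M/K)\,[M:K]^{k-n}f({}^pM).
\end{equation}
We use it as the definition of $T(p)$ for coefficients in any abelian group. By the Gaussian binomial theorem, the coefficient of $\vartheta^{(n)}(L)|T(p)$ at $K$ is
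\begin{equation}\label{Tptheta}
\sum_{x:\,{}^pK\to L}\ \prod_{i=k-n}^{d-j(x)}(1-p^i),
\end{equation}
where $j(x)$ is the rank of the representation $x$ modulo $p$. If $f$ has degree $n$ and $f'(K)=f(K\perp\langle0\rangle)$, we have the Zharkovskaya relation
\begin{equation}\label{zhark}
(f|T(p))(K\perp\langle0\rangle)=(1-p^{k-n})\,(f'|T(p))(K).
\end{equation}
Indeed, a subspace of dimension $j$ of $\F_p^{n-1}$ is the projection of $p^j$ subspaces of $\F_p^n$ of dimension $j$, and of one of dimension $j+1$.

\medskip
By \cite[Lemma 4.2]{KS} there is a lattice $\tilde L$ of signature $(2d,2)$ with $\tilde L_p\cong L_p$ and $\tilde L_\ell\cong{}^pL_\ell$ for $\ell\ne p$. The same computation of Hasse symbols shows that every even lattice of this signature which is unimodular and non-split at $p$ arises in this way. Consider the Shimura variety of $\mathrm{GSpin}(\tilde L\otimes\Q)$ for a level that stabilizes $\tilde L$, is hyperspecial at $p$ and is sufficiently small away from $p$. Let $X$ be the fibre of its smooth integral model \cite{Ki,MP} over $\kappa=\bar\F_p$; it has dimension $2d$. Put $W=W(\kappa)$, with Frobenius $\sigma$. Chow groups have rational coefficients.

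We use the following facts from \cite[\S\S4--6]{MP}. A connected scheme $S$ over the integral model has a positive definite even lattice $E(S)$ of special endomorphisms of the Kuga--Satake abelian scheme, integrality away from $p$ being defined by $\tilde L$. For $K$ positive definite, the representations $K\to E(S)$ are classified by a finite unramified scheme over the integral model. We write $Z(K)$ for its fibre over $\kappa$, and for the associated cycle on $X$.

There is a self-dual quadratic $F$-crystal $\LL$ on $X$, whose de Rham realization contains the isotropic line bundle $\omega=\mathrm{Fil}^1$. At $s\in X(\kappa)$ we have $\LL_s\cong\tilde L\otimes W$, with Frobenius $\varphi=b\sigma$ for some $b\in SO(\LL_s[1/p])$. If $e\in\LL_s$ lifts a generator of $\omega_s$, then
\begin{equation}\label{mazur}
\LL_s':=\{y\in\LL_s\mid\varphi y\in\LL_s\}=\{y\in\LL_s\mid(y,e)\in pW\}.
\end{equation}
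The special endomorphisms of the $p$-divisible group at $s$ form the $\Z_p$-lattice $\Lambda_s=\LL_s^{\varphi=1}$, in which $E(s)\otimes\Z_p$ is saturated. The deformation locus of $x\in\Lambda_s$ is defined by one equation. Moreover, $x$ extends along a square-zero thickening if and only if its crystalline realization on the thickening is orthogonal to $\mathrm{Fil}^1$ \cite[5.16, 5.17]{MP}.

We shall see that $Z(K)$ has pure codimension $n$ if $K$ has rank $n\le d$. Following \cite{Ku1} we put $Z(K\perp\langle0\rangle)=-\omega\cdot Z(K)$, and we let $\Phi^{(n)}$ be the formal Fourier series with coefficients $Z(K)\in\CH^n(X)$.

\medskip
The supersingular locus is described in \cite[Theorems A, C, D, E and \S\S5--7]{HP}; see also \cite[\S2]{LZhu}. Its irreducible components $Y$ are smooth and projective of dimension $d$. One has $E(Y)={}^pL_Y$ with $L_Y$ in the genus of $L$, and by the uniformization theorem every class occurs. Put $\Lambda=E(Y)\otimes\Z_p$, $\Lambda_W=\Lambda\otimes W$, and $\Omega=p^{-1}\Lambda/\Lambda$ with the form $pQ$, so that $\Omega\cong L/pL$. For $s\in Y(\kappa)$ we have $\Lambda_W\subset\LL_s\subset p^{-1}\Lambda_W$ and $\varphi=1\otimes\sigma$. The map $s\mapsto\cL=\varphi^{-1}\LL_s/\Lambda_W$ identifies $Y$ with one of the two components of
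\[
\{\cL\subset\Omega\otimes\kappa\text{ Lagrangian}\mid\dim(\cL\cap\sigma\cL)=d\}.
\]
The subscheme of $Y$ on which given elements of $E(Y)\otimes\Q$ are integral is empty unless they lie in $p^{-1}E(Y)$ and span a totally isotropic subspace $C\subset\Omega$. In that case it is the \emph{reduced} subscheme $Y_C=\{\cL\supset C\}$ \cite[Theorem B]{LZhu}. This is the corresponding variety for $C^\perp/C$, of dimension $d-\dim C$.

We call $s\in Y(\kappa)$ general if $\cL\cap\Omega=0$. Then $E(s)=E(Y)$, and $Y$ is the only component through $s$. By Ogus \cite[\S3]{Og1} there is then a vector $g$ such that any $2k$ consecutive vectors $g_i=\sigma^ig$ form a basis of $\Omega\otimes\kappa$, and $\sigma\cL=\langle g_1,\dots,g_k\rangle$. Hence $g_i\perp g_j$ for $|i-j|<k$, but not for $|i-j|=k$. For linearly independent $y_1,\dots,y_j\in\Omega$ the numbers $(y_a,g)$ are linearly independent over $\F_p$, and $(y_a,g_i)=(y_a,g)^{p^i}$. Moore's determinant therefore gives
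\begin{equation}\label{moore}
\det\bigl((y_a,g_{i+b})\bigr)_{1\le a,b\le j}\ne0\qquad\text{for all }i.
\end{equation}

\section{Hecke operators and spaces of definite theta series}
This section is independent of the later ones.

\begin{theorem}\label{counter}
Let $n\ge1$ and $k=n+1$. Let $\ell\equiv(-1)^k\bmod4$ be a prime, $\chi=(\frac{\cdot}{\ell})$, and $\chi(p)=-1$. Then there is a cusp form $F$ of degree $n$ and weight $k$ which is a linear combination of theta series of positive definite even lattices of $\ell$-power level and character $\chi$, whereas $F|T(p)$ is not such a combination.
\end{theorem}

\begin{proof}
Take $L$ of rank $2k$ and determinant $\ell$. All the lattices in question lie on $V$, since their rational spaces agree at all places other than $\ell$. The action of $Sp_n(\Z[1/\ell])$ on the forms of weight $k$ for the groups $\Gamma(\ell^a)$ extends by continuity to $G=Sp_n(\Q_\ell)$. For a Schwartz function $\alpha$ on $V_\ell^n$ put
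\[
\vartheta(\alpha)=\sum_{x\in L[1/\ell]^n}\alpha(x)\exp(2\pi i\,\mathrm{tr}(Q(x)Z)),
\]
where $Q(x)$ is half the Gram matrix of $x$. This map is equivariant for the Weil representation of $G$, formed with a character $\psi$ of conductor $\Z_\ell$. We extend $T(p)$ to all these forms by using coset representatives that are $\ell$-adically close to $\delta=\mathrm{diag}(1_n,p1_n)$. It then commutes with $G$ up to conjugation by $\delta$.

We first describe a local obstruction. Let $\langle\ ,\ \rangle$ be the symplectic form on $V_\ell^{2n}$. Let $\rho(w)$ be the Heisenberg operators, so that $\rho(w)\rho(w')=\psi(\frac12\langle w,w'\rangle)\rho(w+w')$ and $g\rho(w)=\rho(gw)g$. Put $\alpha^-(x)=\alpha(-x)$ and $\mathcal W_\alpha(w)=(\rho(2w)\alpha^-,\alpha)_{L^2}$. For $c\ge1$, $A\in\mathfrak k_c=\ell^c\mathfrak{sp}_n(\Z_\ell)$ and $g_A=(1+A)(1-A)^{-1}$, one has Howe's formula (cf.\ \cite{Ho})
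\begin{equation}\label{howe}
(g_A\alpha,\alpha)_{L^2}=\int\mathcal W_\alpha(w)\,\psi(\langle Aw,w\rangle)\,dw .
\end{equation}
Indeed, a change of variables shows that the operator defined by the right side intertwines $\rho(w)$ with $\rho(g_Aw)$, so the two sides agree up to a scalar. To see that the scalar is $1$, take the characteristic function $\alpha_0$ of $L_\ell^n$. It is fixed by $g_A$, and $\mathcal W_{\alpha_0}$ is $\|\alpha_0\|^2$ times the characteristic function of the self-dual lattice $\mathbf M=L_\ell^n\times(L_\ell^\#)^n$.

We can write $\langle Aw,w\rangle=\{A,Q(w)\}$ with a perfect pairing between $\mathfrak{sp}_n(\Z_\ell)$ and the symmetric matrices of size $2n$ over $\Z_\ell$. For a symmetric matrix $\xi$ let $P_\xi$ be the average of $\psi(-\{A,\xi\})g_A$ over $\mathfrak k_c$. By \eqref{howe},
\begin{equation}\label{obstr}
P_\xi\text{ kills every }\vartheta(\alpha)\text{, unless }\xi\equiv Q(w)\bmod\ell^{-c}\text{ for some }w\in V_\ell^{2n}.
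\end{equation}

We now construct $F$. The space $V_p$ has Witt index $n$, and $V_\ell$ is isotropic. By weak approximation $L$ has a primitive sublattice ${}^pK$ of rank $n$, with $K$ even, whose orthogonal complement is isotropic over $\Q_\ell$. Let $x_0\in L^n$ be a basis of it. Choose $y_0\in L_\ell^n$ orthogonal to it, such that the entries of $w_0=(x_0,y_0)$ are a basis of a subspace $V_0$ with $V_\ell=V_0\perp H$, where $H$ is a hyperbolic plane. For large $c$ put
\[
\alpha=\rho(\ell^{-c}w_0)\alpha_0,\qquad\xi=\ell^{-2c}Q(w_0).
\]
On the support $\ell^{-c}w_0+\mathbf M$ of $\mathcal W_\alpha$ we have $Q(w)\equiv\xi\bmod\ell^{-c}$. So \eqref{howe} and unitarity give $g_A\alpha=\psi(\{A,\xi\})\alpha$, and $P_\xi\alpha=\alpha$.

For $\gamma\in Sp_n(\Z_\ell)$ the function $\gamma\alpha=\rho(\ell^{-c}\gamma w_0)\gamma\alpha_0$ is supported within a bounded distance of $\ell^{-c}$ times the first half of $\gamma w_0$. For large $c$, uniformly in $\gamma$, this support consists of linearly independent $n$-tuples. Hence $\vartheta(\alpha)$ is a cusp form, and the $G$-module $\Pi$ it generates is unitary and admissible. Every nonzero subquotient of $\Pi$ is thus a quotient of $\Pi$, and is not killed by $P_\xi$.

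Up to a constant, $x\mapsto\alpha(\ell^{-c}x)$ is the characteristic function of $x_0+\ell^cL_\ell^n$ multiplied by $\psi(\pm\ell^{-2c}\sum_i(y_{0,i},x_i))$. Let $\alpha_1$ be the average of this product over $GL_n(\Z_\ell)$, and put $F=\vartheta(\alpha_1)\in\Pi$. The function $\alpha_1$ is supported on $L_\ell^n$, and $\alpha_1(x)$ depends only on the submodule of $L/\ell^{2c}L$ generated by $x$. By M\"obius inversion, $F$ is a linear combination of the $\vartheta^{(n)}(M)$ with $\ell^{2c}L\subseteq M\subseteq L$.

The coefficient of $F|T(p)$ at $K$ is the finite sum \eqref{Tptheta} with the extra weight $\alpha_1(x)$. For large $c$ only $x\in x_0GL_n(\Z_\ell)$ contribute. Such an $x$ is a basis of our primitive sublattice, so $j(x)=n$ and $\alpha_1(x)=\alpha_1(x_0)$. This value is positive because $y_0\perp x_0$. Thus $F|T(p)\ne0$.

It follows that the $G$-module generated by $F|T(p)$ is not killed by $P_{\xi'}$, where $\xi'$ is the conjugate of $\xi$ by $\delta^{\pm1}$. Here $\ell^{2c}\xi'$ is independent of $c$ and is a matrix for the space ${}^pV_0$. Suppose that $F|T(p)$ were a combination of theta series as in the theorem. For large $c$, \eqref{obstr} would then show that $V_\ell$ represents ${}^pV_0$. The complement has the determinant of $H$, so $V_\ell\cong{}^pV_0\perp H\cong{}^pV_\ell$. But the Hasse symbols of these spaces differ by $\chi(p)=-1$.
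\end{proof}

\begin{remark}
The theorem does not specify the power of $\ell$. In particular we make no claim for prime level.
\end{remark}

\section{Special endomorphisms and a formal group}
Let $s$ be a geometric point of $X$. If $s$ is supersingular, all slopes of $\varphi$ are zero, and we give $s$ the height $\infty$. Otherwise the Newton--Hodge decomposition \cite[1.6.1]{Ka} and the uniqueness of the one-dimensional formal group of given height yield
\begin{equation}\label{katz}
\LL_s=\langle f_1,\dots,f_h,e_1,\dots,e_h\rangle\perp(\Lambda_s\otimes W),\qquad\varphi f_i=f_{i+1}\ (i<h),\quad\varphi f_h=p^{-1}f_1,
\end{equation}
where the $f_i$ and the $e_i$ are dual bases of the parts of negative and positive slope. We call $h$ the height of $s$. Now $\varphi$ fixes $f_1\wedge\dots\wedge e_h$, and $(\det\LL_s)^{\varphi=1}\cong\det\tilde L_p$. Hence
\begin{equation}\label{nonsplit}
\Lambda_s\text{ is unimodular and non-split of rank }2k-2h,\text{ and in particular }h\le d.
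\end{equation}
Let $X_h$ be the reduced closed subscheme of points of height at least $h$. Then $X_1=X$, and $X_k$ is the supersingular locus.

Fix $s\in X(\kappa)$, and let $(R,\m)$ be the completed local ring of $X$ at $s$. Choose isotropic $e,f\in\LL_s$ with $(e,f)=1$ such that $e$ lifts a generator of $\omega_s$. For finite height we take $e=e_h$ and $f=f_h$. Let $u_1,\dots,u_{2d}$ be a basis of $U=\langle e,f\rangle^\perp$. Put $\tilde R=W[[z_1,\dots,z_{2d}]]$, $I=(z_1,\dots,z_{2d})$, $\sigma z_i=z_i^p$ and $z=\sum z_iu_i$. Let $u$ be the Eichler transformation with $uf=f$ and $u^{-1}e=e+z-Q(z)f$. By \cite[\S1.5, 2.3.5]{Ki} we may identify $R$ with $\tilde R/p$ in such a way that the crystal has the value $\LL_s\otimes\tilde R$ on $\tilde R$, with $\mathrm{Fil}^1$ spanned by $e$ and with Frobenius $\tilde\varphi=u\circ(\varphi\otimes\sigma)$.

\begin{proposition}\label{fg}
There are a one-dimensional formal group law $F$ over $R$, elements $v_1,v_2,\ldots\in R$, and a homomorphism $t:\Lambda_s\to F(\m)$ with the following properties.
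\begin{itemize}
\item[(1)] $[p]_F(\xi)$ is the sum in $F$ of the terms $v_i\xi^{p^i}$, $i\ge1$.
\item[(2)] The deformation locus of $x\in\Lambda_s$ is defined by $t(x)=0$.
\item[(3)] A point of $\mathrm{Spec}\,R$ has height at least $h$ if and only if $v_1,\dots,v_{h-1}$ vanish there.
\item[(4)] Modulo $\m^2$ one has $t(x)\equiv(x,z)$, and $v_i\equiv(p\varphi^if,z)$ for $i$ less than the height of $s$.
\end{itemize}
\end{proposition}

For K3 surfaces the model is the obstruction, with values in the formal Brauer group, to deforming a line bundle \cite{Ar}. The logarithm below is patterned on \cite{St}. Horizontal sections are used to study deformations of special endomorphisms in \cite{MST}.

\begin{proof}
Put $\Psi y=\tilde\varphi(y-(y,e)f)$. By \eqref{mazur} this $\sigma$-linear map preserves $\LL_s\otimes\tilde R$, and $a_i=p(\Psi^{i-1}\tilde\varphi f,e)$ lies in $\tilde R$. Iterating $\tilde\varphi y=\Psi y+\sigma((y,e))\tilde\varphi f$ gives
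\begin{equation}\label{iter}
(\tilde\varphi^jy,e)=(\Psi^jy,e)+\sum_{i=1}^j\frac{a_i}p\,\sigma^i\bigl((\tilde\varphi^{j-i}y,e)\bigr).
\end{equation}
Put $b_j=(\tilde\varphi^jf,e)\in p^{-j}\tilde R$ and $\log(\xi)=\sum_{j\ge0}b_j\xi^{p^j}$. Since $\Psi f=0$, we obtain
\[
\log(\xi)=\xi+\sum_{i\ge1}\frac{a_i}{p}\,(\sigma^i_*\log)(\xi^{p^i}),
\]
where $\sigma_*$ acts on coefficients. By the functional equation lemma \cite[\S2.2]{Ha}, this is the logarithm of a $p$-typical formal group law over $\tilde R$. Its Hazewinkel generators $\tilde v_i\in\tilde R$ are defined by
\begin{equation}\label{haz}
pb_j=\sum_{i=1}^jb_{j-i}\,\tilde v_i^{\,p^{j-i}}.
\end{equation}
Let $F$ and $v_i$ be the reductions modulo $p$. Then (1) holds by \cite[A2.2.3, A2.2.4]{Ra}.

For $x\in\Lambda_s$ let $\tilde x\in\LL_s\otimes W[1/p][[z]]$ be the horizontal section with initial value $x$. By uniqueness $\tilde\varphi\tilde x=\tilde x$. Put $\lambda_x=(\tilde x,e)-(x,e)$, and note that $(x,e)\in pW$ by \eqref{mazur}. On series without constant term consider the operator $D=1-\sum_i(a_i/p)\sigma^i$. Since $\Psi^j\tilde x\equiv\Psi^jx$ modulo terms of degree $\ge p^j$, formula \eqref{iter} shows that $D\lambda_x\in\tilde R$. For $\tau\in I$ we also have $D\log(\tau)\in\tilde R$. This follows from the functional equation, because $(\sigma^i\tau)^{p^j}\equiv\tau^{p^{i+j}}\bmod p^{j+1}$.

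We claim that $\tilde t(x)=\log^{-1}(\lambda_x)$ lies in $I$. Suppose that the sum $\tau$ of its terms of degree $<j$ is integral. The integral series $D(\lambda_x-\log\tau)$ begins with the part of degree $j$ of $\tilde t(x)$, so that part is integral as well. This proves the claim. Let $t(x)$ be the reduction of $\tilde t(x)$. As $\lambda_x$ is additive in $x$, the map $t$ is a homomorphism.

Both loci in (2) are given by principal ideals of a regular ring. By the valuative criterion for integral dependence it suffices to compare them on arcs $R\to\kappa[[\pi]]$. Lift an arc to a map $\tilde R\to W[[\pi]]$ sending $I$ into $(\pi)$. Assume that $x$ extends to $\kappa[\pi]/\pi^j$ and that $\pi^j\mid t(x)$; both hold for $j=1$. Let $\mathcal D\subset W[1/p][[\pi]]$ be the $p$-adically completed divided power envelope of $(p,\pi^j)$. The realization of $x$ over $\mathcal D$ is horizontal, so it is the pull-back of $\tilde x$. The obstruction to extending $x$ one step further is therefore the image of
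\[
(\tilde x,e)=(x,e)+\tilde t(x)+\sum_{i\ge1}b_i\,\tilde t(x)^{p^i}
\]
in $\kappa[\pi]/\pi^{j+1}$, where $(\pi^j)$ has the trivial divided powers. The $i$-th term of the sum is $(p^i)!\,b_i\in\tilde R$ times the $p^i$-th divided power of $\tilde t(x)\in(p,\pi^j)$. These terms tend to zero $p$-adically and map to zero. So the obstruction is $t(x)\bmod\pi^{j+1}$, and (2) follows by induction on $j$.

For (3), take a geometric point $R\to\kappa'$ and its $\sigma$-equivariant lift $\tilde R\to W'=W(\kappa')$. The crystal $(\LL,\varphi)$ of the point is obtained by base change, and $b_j$ becomes $(\varphi^jf,e)$. By induction on $h$, using \eqref{haz}, \eqref{mazur} and $\LL=W'f+\LL'$, the following are equivalent:
\begin{equation}\label{equiv}
\tilde v_1,\dots,\tilde v_{h-1}\in pW';\qquad b_1,\dots,b_{h-1}\in W';\qquad p\varphi^i\LL\subseteq\LL\text{ for }i\le h.
\end{equation}
If they hold, then $\tilde v_h\equiv pb_h\bmod p$. At a point of finite height, \eqref{katz} shows that the last condition means height at least $h$. At a supersingular point the $b_j$ are bounded. Then all $v_i$ vanish, since the logarithm of a formal group of finite height is unbounded.

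Finally, modulo terms of degree $\ge2$ we have $\tilde x\equiv ux$ and $\tilde\varphi^jf\equiv u\varphi^jf$. Hence $\tilde t(x)\equiv(x,z)$ and $b_j\equiv(\varphi^jf,e)+(\varphi^jf,z)$. Let $i$ be less than the height of $s$, and $j\le i$. By \eqref{equiv}, $pb_j$ is integral in degrees $\le1$, and $\tilde v_j^{\,p}\in(p,I)^3\subset(p^2,I^2)$. So \eqref{haz} gives $\tilde v_i\equiv(p\varphi^if,z)$ modulo $(p,I^2)$.
\end{proof}

\begin{lemma}\label{transv}
Let $y_1,\dots,y_a\in\Lambda_s$ be linearly independent modulo $p$.
\begin{itemize}
\item[(1)] If $s$ has finite height $h$, then $v_1,\dots,v_{h-1},t(y_1),\dots,t(y_a)$ are linearly independent in $\m/\m^2$.
\item[(2)] If $s$ is a general point of $Y$ and $a\le d$, then $v_1,\dots,v_{d-a},t(y_1),\dots,t(y_a)$ generate the ideal of $Y$ in $R$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (1) follows from Proposition \ref{fg}(4), since $p\varphi^if=f_i$.

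In (2) all the elements vanish on $Y$, so it suffices to show that their linear terms are independent. The image of $\LL_s'=We+U+pWf$ in $\Omega\otimes\kappa$ is $\cL\cap\sigma\cL=\langle g_1,\dots,g_d\rangle$. Dualizing \eqref{mazur} gives
\begin{equation}\label{fil1}
We+p\LL_s=p\varphi^{-1}\LL_s+p\LL_s\subseteq\Lambda_W.
\end{equation}
Hence $U$ maps onto $\langle g_1,\dots,g_d\rangle$. The linear terms of $v_i$ and $t(y)$ are the pairings of this space with the images of $\varphi^if$ and $y/p$.

The image of $\varphi^if$ lies in $\langle g_{i+1},\dots,g_{i+k}\rangle$ and involves $g_{i+k}$. It is therefore orthogonal to $g_{i+1},\dots,g_d$ but not to $g_i$. So the linear terms of $v_1,\dots,v_{d-a}$ have the common kernel $\langle g_{d-a+1},\dots,g_d\rangle$. On this kernel those of the $t(y_j)$ are independent by \eqref{moore}.
\end{proof}

The next lemma is known for K3 surfaces \cite{GeK,Og2}.

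\begin{lemma}\label{strata}
For $1\le h\le k$ the scheme $X_h$ has pure codimension $h-1$, and its ideal in $R$ is $(v_1,\dots,v_{h-1})$. For $h\le d$ one has $X_{h+1}=(p^h-1)\,\omega\cdot X_h$ in $\CH^h(X)$.
\end{lemma}
\begin{proof}
As a set, $X_h$ is locally defined by $h-1$ equations. The points of finite height $h'$ form a set of codimension $h'-1$ by Lemma \ref{transv}(1), and $X_k$ has codimension $k-1$. This gives the codimension. It also shows that, for $h\le d$, the points of height $h$ are dense in $X_h$.

Assume the assertion on the ideal for some $h\le d$. Over the perfection of $X_h$ the operator $p\varphi^h$ preserves $\LL$ and $\LL'$, by \eqref{equiv}. It induces a $p^h$-linear endomorphism of $\LL/\LL'=\omega^{-1}$, that is, a section of $\omega^{p^h-1}$. Some $p^a$-th power of this section descends to $X_h$, where it is locally $v_h^{p^a}$. Its divisor is $p^aX_{h+1}$, by Lemma \ref{transv} at general points of $X_{h+1}$. This proves the formula. It also shows that the complete intersection $R/(v_1,\dots,v_h)$ is generically reduced, hence reduced. This completes the induction.
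\end{proof}

\section{Action of $T(p)$ and the supersingular locus}
We can now state the congruence relation.

\begin{theorem}\label{main}
Let $1\le n\le d$ and $h=k-n$, and let $K$ be positive definite and even of rank $n$. Then $Z(K)$ has pure codimension $n$ and meets $X_h$ properly.
\begin{itemize}
\item[(1)] The multiplicity of a supersingular component $Y$ in $Z(K)\cdot X_h$ is
\[
\sum_M[M:K]^h\,r({}^pL_Y,M),
\]
where $M$ runs over the lattices containing $K$ with $p$-power index.
\item[(2)] There is an equality of cycles
\[
\sum_{K\subseteq M\subseteq p^{-1}K}\mu(M/K)\,[M:K]^h\;Z({}^pM)\cdot X_h=\sum_Yr(L_Y,K)\;Y.
\]
\item[(3)] With coefficients in $\CH^d(X)$, the singular ones included,
\[
\bigl(\Phi^{(n)}|T(p)\bigr)\cdot X_{k-n}=\sum_Y\vartheta^{(n)}(L_Y)\;Y.
\]
\end{itemize}
\end{theorem}

The main step of the proof is a statement about formal groups alone.

\begin{proposition}\label{length}
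Let $(A,\m)$ be a complete regular local ring of characteristic $p$ and dimension $n$, and let $q=p^h$ with $h\ge1$. Let $F$ be a formal group law over $A$ such that $[p]_F(\xi)$ is the sum in $F$ of terms $w_i\xi^{qp^{i-1}}$, $i\ge1$, with $w_i\in\m$. Let $\Gamma\cong\Z_p^n$, and let $t:\Gamma\to F(\m)$ be a homomorphism. Assume that
\begin{equation}\label{T}
\m=(w_1,\dots,w_{n-a},t(y_1),\dots,t(y_a))
\end{equation}
whenever $0\le a\le n$ and $y_1,\dots,y_a\in\Gamma$ are linearly independent modulo $p$. Then for every $K\subseteq\Gamma$ of finite index
\[
\len A/(t(K))=\sum_{K\subseteq M\subseteq\Gamma}[M:K]^h.
\]
\end{proposition}

Since $t(p^a\Gamma)\subseteq\m^{a+1}$, the map $t$ is continuous. So the ideal $(t(K))$ is generated by the images of a basis of $K$. We first determine the valuations along one branch.

\begin{lemma}\label{branch}
In this situation write $\Gamma=\Gamma_0\oplus\Z_py$. Let $\fq$ be a prime ideal with $\dim A/\fq=1$, such that $M_\fq=\{x\in\Gamma_0\mid t(x)\in\fq\}$ has finite index in $\Gamma_0$. Put $B=\Gamma_0/M_\fq$. Let $\val$ be the valuation of the normalization $O$ of $A/\fq$, scaled so that its minimum on $\m$ is $1$. Then $w_1\notin\fq$, and for all $a\ge0$
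\[
\val t(p^ay)=\nu_a:=\sum_{c=0}^aq^c\,\bigl|B[p^c]\bigr|.
\]
\end{lemma}
\begin{proof}
Let $G$ be the image of $\Gamma$ in $F(\m_O)$, written additively. It contains $B$ with cyclic quotient, so its rank over $\Z_p$ is at most $1$. Let $j$ be the least index with $\val w_j=1$; by \eqref{T} we have $j\le n$. Since $[p]_F(\xi)\equiv\sum w_i\xi^{qp^{i-1}}\bmod\m^2$, the series $[p]_F(\xi)/w_j$ is a power series in $\xi^q$ over $O$, of Weierstrass degree $p^{j-1}$ in that variable. Hence $|G[p]|\le p^{j-1}$.

The subgroup $\Gamma^+=\{x\mid\val t(x)>1\}$ contains $p\Gamma$ and the kernel of $\Gamma\to G$. By \eqref{T} with $a=n-j+1$, we have $\dim\Gamma^+/p\Gamma\le n-j$. Therefore
\[
j\le\dim\Gamma/\Gamma^+\le\dim G/pG=\mathrm{rank}\,G+\dim G[p]\le j,
\]
and equality holds throughout. So $G=B\oplus\Z_p\,t(y)$, every element of $G\setminus pG$ has valuation $1$, and $|B[p]|=p^{j-1}$. The last equality accounts for all zeros of $[p]_F$, so that
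\[
[p]_F(\xi)=w_j\prod_{b\in B[p]}(\xi-b)^q\cdot(\text{a unit of }O[[\xi]]).
\]
The coefficient of $\xi^q$ shows that $w_1\ne0$ in $O$. Differences in $F$ and in $O$ agree up to units, so we also get
\begin{equation}\label{rec}
\val(p\gamma)=1+q\sum_{b\in B[p]}\val(\gamma-b)\qquad(\gamma\in G).
\end{equation}

Say that $\gamma$ has depth $a$ if $\gamma\in p^aG\setminus p^{a+1}G$, and give $0$ infinite depth. We show by induction that elements of depth $a$ have valuation $\nu_a$. This is known for $a=0$. An element of depth $a+1$ is $p\gamma$ with $\gamma$ of depth $a$. For $b\in B[p]$ we have $\gamma-b\notin p^{a+1}G$, because $p(\gamma-b)=p\gamma$. Thus the depth of $\gamma-b$ is the minimum of $a$ and the depth of $b$. By \eqref{rec} and the induction hypothesis,
\[
\val(p\gamma)=1+q\sum_{c=0}^aq^c\,\bigl|B[p^c]\bigr|\cdot\bigl|B[p]\cap p^cB\bigr|=1+\sum_{c=0}^aq^{c+1}\bigl|B[p^{c+1}]\bigr|=\nu_{a+1}.
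\]
As $t(p^ay)$ has depth $a$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{length}]
We use induction on $n$, the case $n=0$ being trivial. Write $\Gamma=\Gamma_0\oplus\Z_py$ and $K=K_0\oplus\Z_pp^ay$. The ring $A/(t(y))$ and the lattice $\Gamma_0$ satisfy the hypotheses. So the formula holds when $a=0$, for every $K_0\subseteq\Gamma_0$ of finite index. In particular $A/(t(K_0))$ is a complete intersection of dimension one. Its minimal primes are the $\fq$ of Lemma \ref{branch} with $M_\fq\supseteq K_0$.

For such a $\fq$, choose a basis $x_i$ of $M_\fq$ such that suitable $p^{a_i}x_i$ form a basis of $K_0$. Since $w_1\notin\fq$, the element $t(p^{a_i}x_i)$ is a unit of $A_\fq$ times the $q^{a_i}$-th power of $t(x_i)$. The $t(x_i)$ form a regular sequence in $A_\fq$, so
\[
\len A_\fq/(t(K_0))=[M_\fq:K_0]^h\,\len A_\fq/(t(M_\fq)).
\]
Let $\ord_\fq$ be the order function of $A/\fq$; it is proportional to $\val$. For $M_0\subseteq\Gamma_0$ of finite index put
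\[
m(M_0)=\sum_{\fq:\,M_\fq=M_0}\len A_\fq/(t(M_0))\cdot\ord_\fq t(y).
\]
Lemma \ref{branch} and the additivity of lengths over minimal primes \cite[A.2.7]{Fu} give
\begin{equation}\label{sum}
\len A/(t(K))=\sum_{K_0\subseteq M_0\subseteq\Gamma_0}[M_0:K_0]^h\,m(M_0)\sum_{c=0}^aq^c\,\bigl|(\Gamma_0/M_0)[p^c]\bigr|.
\end{equation}
For $a=0$ the left side equals $\sum_{M_0}[M_0:K_0]^h$, for every $K_0$. By induction on the index, $m(M_0)=1$ for all $M_0$.

Finally, the lattices between $K$ and $\Gamma$ are exactly the $M=M_0+\Z_p(p^{a-c}y+b)$ with $K_0\subseteq M_0\subseteq\Gamma_0$, $0\le c\le a$ and $b\in(\Gamma_0/M_0)[p^c]$. Each occurs once, and $[M:K]=p^c[M_0:K_0]$. So \eqref{sum} is the asserted sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Over the completed local ring $R$ at $s$, the scheme $Z(K)$ is the disjoint union of the loci $t(xK)=0$, taken over the representations $x:K\to E(s)$. Fix $x$, and let $\Gamma$ be the saturation of $xK\otimes\Z_p$ in $\Lambda_s$. The lattices $M\supseteq K$ of $p$-power index to which $x$ extends correspond to the lattices between $xK\otimes\Z_p$ and $\Gamma$. We identify them.

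Suppose that $s$ has finite height $h'$. Modulo $v_1,\dots,v_{h'-1}$, the series $[p]_F(\xi)$ is a unit times $\xi^{p^{h'}}$. Choose a basis of $\Gamma$ adapted to $M$. Lemma \ref{transv}(1) then shows:
\begin{equation}\label{finite}
\begin{gathered}
\text{on $X_{h'}$ the locus $t(\Gamma)=0$ is smooth of codimension $n$, and}\\
\text{the locus $t(M)=0$ is this one with multiplicity $[\Gamma:M]^{h'}$.}
\end{gathered}
\end{equation}
So the part of $Z(K)$ of height $h'$ has dimension $2d-(h'-1)-n=d-(h'-h)$, while the supersingular part has dimension at most $d$. This proves the assertions on dimensions. It also shows that each component of $Z(K)\times_XX_h$ is either generically of height $h$ or lies over some $Y$. By Lemma \ref{strata} this scheme is a local complete intersection, so its cycle is $Z(K)\cdot X_h$.

Let $s$ be a general point of $Y$. Let $A$ be the completed localization of $R/(v_1,\dots,v_{h-1})$ at the ideal of $Y$. By Lemma \ref{transv}(2), $A$ is regular of dimension $d-(h-1)=n$ and satisfies \eqref{T} with $w_i=v_{h-1+i}$. By Proposition \ref{length}, the representation $x$ contributes $\sum_{K\subseteq M\subseteq\Gamma}[M:K]^h$ to the multiplicity of $Y$. Summing over $x$ gives (1).

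We prove (2) on the scheme $Z({}^pK)$, of which the $Z({}^pM)$ are closed subschemes. So we fix $x:{}^pK\to E(s)$, and define $\Gamma$ as before. It is enough to consider points of height $h$ and general supersingular points.

If $s$ has height $h$, then by \eqref{finite} the multiplicity on the left is
\[
\sum_{K\subseteq M\subseteq\Gamma}\mu(M/K)[M:K]^h[\Gamma:M]^h=[\Gamma:K]^h\sum_{K\subseteq M\subseteq\Gamma}\mu(M/K).
\]
By \eqref{moebius} this vanishes unless $xK\otimes\Z_p=\Gamma$. In that case $\Gamma/p\Gamma$ would be a totally isotropic subspace of dimension $n$ of $\Lambda_s/p\Lambda_s$. This is impossible, since by \eqref{nonsplit} that space is non-split of dimension $2n$.

If $s$ is a general point of $Y$, the multiplicity is
\[
\sum_{K\subseteq M\subseteq M'\subseteq\Gamma}\mu(M/K)[M:K]^h[M':M]^h=\sum_{M'}[M':K]^h\sum_{K\subseteq M\subseteq M'}\mu(M/K)=1.
\]
There are $r(L_Y,K)$ representations $x:{}^pK\to E(Y)={}^pL_Y$. This proves (2).

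For (3) we use induction on $n$, starting from the equality $X_k=\sum Y$ for $n=0$. Only coefficients at lattices $K_0\perp\langle0\rangle$ remain to be treated. By \eqref{zhark} and Lemma \ref{strata}, the coefficient on the left is
\[
(1-p^h)(-\omega)\cdot(Z|T(p))(K_0)\cdot X_h=(Z|T(p))(K_0)\cdot X_{h+1}.
\]
By induction this equals $\sum_Yr(L_Y,K_0)\,Y$, which is the coefficient on the right.
\end{proof}

\begin{remark}
a) For $n=d$ the constant term of (3) is $\sum Y=\prod_{i=1}^d(p^i-1)\,\omega^d$. This factor is the number $\lambda_p(L)$ of \cite[Theorem 4.3]{KS}.

b) For $d=1$ the local multiplicities in (1) are the numbers $1+p+\dots+p^a$ found for Hirzebruch--Zagier divisors in \cite{Te}.
\end{remark}

\section{Action of $T(p)$ on the theta series of a lattice}
Every lattice in the genus of $L$ is isometric to some $L_Y$. The following formula therefore describes the action of $T(p)$ on all their theta series of degree $n<k$.

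\begin{theorem}\label{converse}
For $1\le n\le d$ and every supersingular component $Y$,
\[
\vartheta^{(n)}(L_Y)\,|\,T(p)=\prod_{i=1}^{d-n}(p^i-1)^{-1}\cdot\deg\bigl(\Phi^{(n)}\cdot\omega^{d-n}\cdot Y\bigr).
\]
\end{theorem}

We need the degrees of the varieties $Y_C$ (compare \cite{LZ}).

\begin{lemma}\label{degree}
If $\dim Y_C=c$, then $\deg(\omega^c\cdot Y_C)=\prod_{i=1}^c(p^i-1)$.
\end{lemma}
\begin{proof}
Put $\cN=\cL\cap\sigma\cL$. Identify $\Omega$ with $E(Y)/p$, and map $\Omega\otimes\mathcal O_Y$ to the de Rham realization of $\LL$. By \eqref{fil1} this map sends $\cL$ onto $\omega$ with kernel $\cN$. So $\omega\cong\cL/\cN$. Replacing $\Omega$ by $C^\perp/C$, we may assume that $C=0$ and $\dim Y=c\ge1$. Since $\sigma\cL/\cN$ is dual to $\cL/\cN$, we get
\[
2\omega=-(p-1)\,c_1(\cL),\qquad(p+1)\,\omega=-(p-1)\,c_1(\cN).
\]
If $c=1$, then $Y$ is one ruling of a quadric surface and $\deg\cL=-2$. Hence $\deg\omega=p-1$.

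In general let $J\subset\Omega$ be totally isotropic of dimension $c$. The determinant of the pairing $\cN\times J\to\mathcal O_Y$ is a section of $\det\cN^{-1}$. It vanishes on $Y_y$ for each line $y\subset J$. It vanishes nowhere else. Indeed, suppose that $C'=\cL\cap\Omega$ meets $J$ trivially. Then $C'\cap J^\perp=0$, because $J^\perp/J$ is anisotropic, and $\cN/C'$ pairs perfectly with $J\cap C'^\perp$ by \eqref{moore}.

The stabilizer of $J$ in $SO(\Omega)$ permutes the lines of $J$ transitively. So $\omega=\gamma\sum_{y\subset J}Y_y$ for some $\gamma\in\Q$. Choose a totally isotropic $J'$ of dimension $c-1$ with $J'\cap J=0$. The curve $Y_{J'}$ meets only the divisor $Y_y$ with $y=J\cap J'^\perp$, and meets it in one reduced point. Thus $\gamma=p-1$. As $J$ contains $(p^c-1)/(p-1)$ lines, the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
By \eqref{zhark} and Lemma \ref{degree} it suffices to compare coefficients at positive definite $K$. Representations $K\to p^{-1}E(Y)$ are the same as representations $x:{}^pK\to L_Y$. By Section 2, $Z(K)\times_XY$ is the disjoint union over these $x$ of the smooth varieties $Y_C$. Here $C$ is the image of $x$ modulo $p$, of dimension $j=j(x)$.

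The map $Z(K)\to X$ is locally a regular embedding. By the lifting criterion of Section 2 its conormal bundle is $K\otimes\omega$. On $Y_C$ this bundle maps onto the conormal bundle of $Y_C$ in $Y$. The kernel is $\ker(K/pK\to C)\otimes\omega$, because the corresponding endomorphisms extend over $Y$ and the ranks agree. So the excess bundle is $(\omega^{-1})^{\oplus(n-j)}$. By the excess intersection formula \cite[Theorem 6.3]{Fu} and Lemma \ref{degree}, the contribution of $x$ to $\deg(Z(K)\cdot\omega^{d-n}\cdot Y)$ is
\[
(-1)^{n-j}\prod_{i=1}^{d-j}(p^i-1)=\prod_{i=1}^{d-n}(p^i-1)\prod_{i=k-n}^{d-j}(1-p^i).
\]
Comparison with \eqref{Tptheta} finishes the proof.
\end{proof}

Together the two theorems show that $T(p)^2$ acts through the intersection matrix of the supersingular components.

\begin{corollary}\label{square}
$\displaystyle\vartheta^{(d)}(L_Y)\,|\,T(p)^2=\sum_{Y'}\deg(Y\cdot Y')\,\vartheta^{(d)}(L_{Y'})$.
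\end{corollary}
\begin{proof}
Apply $T(p)$ to Theorem \ref{converse} and insert Theorem \ref{main}(3).
\end{proof}

\section{Split primes and odd rank}
Let $L^\flat$ be any even lattice of signature $(m-2,2)$ with $m\ge3$, and let $p$ be an odd prime not dividing its determinant. Define $X^\flat$, $E^\flat$ and $Z^\flat$ as before. Put
\[
(\varrho,\varepsilon)=(0,1),\qquad(1,2),\qquad(2,2p+2),
\]
according as $m$ is even and $L^\flat_p$ is non-split, $m$ is odd, or $m$ is even and $L^\flat_p$ is split. Let $2k=m+\varrho$ and $d=k-1$.

The supersingular components $Y^\flat$ have dimension $d-\varrho$ and codimension $d$. Moreover $E^\flat(Y^\flat)\otimes\Z_p=P'\perp\Lambda'$, where $\Lambda'$ is $p$-modular and $P'$ has rank $\varrho$ and is anisotropic modulo $p$ \cite{HP}. So the vectors of $E^\flat(Y^\flat)$ with $p\mid Q(x)$ form a lattice, which we write as ${}^pL_{Y^\flat}$.

Choose a positive definite even lattice $P$ of rank $\varrho$, anisotropic modulo $p$, such that $\tilde L=L^\flat\perp P$ is non-split at $p$. For compatible levels there is a finite unramified map $X^\flat\to X$. It identifies $X^\flat$ formally locally with the deformation locus of $P$, and $E^\flat$ with the orthogonal complement of $P$ in $E$ (\cite[\S7]{MP}, \cite[\S3.2]{LZhu}). Let $X_h^\flat$ be the pull-back of $X_h$.

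\begin{theorem}\label{general}
Let $K$ be positive definite and even of rank $n$, with $1\le n\le d$, and let $h=k-n$. Then there is an equality of cycles on $X^\flat$
\[
\sum_{K\subseteq M\subseteq p^{-1}K}\mu(M/K)\,[M:K]^h\;Z^\flat({}^pM)\cdot X^\flat_h=\varepsilon\sum_{Y^\flat}r(L_{Y^\flat},K)\;Y^\flat.
\]
\end{theorem}
\begin{proof}
Fix $s\in X^\flat(\kappa)$ and $x:{}^pK\to E^\flat(s)$, and let $R$ be the completed local ring of $X$ at $s$. Theorem \ref{main}(2) was proved on $Z({}^pK)$, so it holds in $\mathrm{Spec}\,R$ for this $x$ alone. The right side is then the sum of those $Y\ni s$ with $xK\subset E(Y)$.

All the schemes in this identity are Cohen--Macaulay of dimension $d$. The $\varrho$ equations $t(P)=0$ cut them down to dimension $d-\varrho$. At finite height this follows from \eqref{finite} applied to $xK\perp P$, and the supersingular locus of $X^\flat$ has this dimension. So the identity persists for the scheme-theoretic intersections with $X^\flat$. On the right these intersections are reduced, being of the form $Y_C$.

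In particular both sides are supported on the supersingular locus, and we may take $s$ to be a general point of some $Y^\flat$. Then $\Lambda_s=P_p\perp P'\perp\Lambda'$. The components $Y\ni s$ correspond to the $p$-modular sublattices of full rank in $\Lambda_s$, hence to the Lagrangians of $(P_p\perp P')/p$. This space of dimension $2\varrho$ is split, since some $Y$ passes through $s$. So it has $\varepsilon$ Lagrangians. Each of the corresponding lattices contains $pP'\perp\Lambda'$, and therefore $xK$. Thus each of the $r(L_{Y^\flat},K)$ representations $x$ contributes $\varepsilon\,Y^\flat$.
\end{proof}

\begin{remark}
a) For odd $m$ and $n=d$, the cycles on the left have the codimension $(m-1)/2$ of Kudla's arithmetic theta lifts.

b) The product of two modular curves gives a check, with $m=4$, $\varrho=2$ and $n=2$. By \cite{GK}, binary lattices of endomorphisms with invariants $(0,0)$, $(0,2)$ and $(2,2)$ have multiplicities $1$, $2+p$ and $2+4p+3p^2$ modulo $p$. As the theorem requires,
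\[
(2+4p+3p^2)-p(p+1)(2+p)+p^3=2p+2.
\]
\end{remark}

\section{Connection with the conjectures of Tate and Beilinson}
We return to the lattice $\tilde L$ of Section 2 and take $n=d$. The variety $X$ then carries two kinds of cycles of middle dimension: special cycles, which come from characteristic zero, and supersingular components. Tian and Xiao \cite{TX} and Xiao and Zhu \cite{XZ} use components of the second kind to prove cases of the Tate conjecture. They impose a genericity condition on Satake parameters, which makes the intersection matrix nondegenerate. Our relations compare the two kinds of cycles in the Chow group, without such a condition.

Let $\mathcal M=M_k(\Gamma_0^{(d)}(N),\chi)$ and $T=T(p)$. By the dimension statement in Theorem \ref{main}, the integral special cycles of codimension at most $d$ are flat over $\Z_{(p)}$. So $\Phi=\Phi^{(d)}$ is the specialization of Kudla's series in characteristic zero. That series is modular by \cite{Zh,BR}, and hence $\Phi\in\mathcal M\otimes_\C\CH^d(X)_\C$. The operator $T$ is diagonalizable on all of $\mathcal M$ \cite{Ev}. Write $\Phi=\Phi_0+\Phi_1$ according to the decomposition $\mathcal M=\ker T\oplus\im T$.

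Let $\Theta\subseteq\mathcal M$ be the span of the series $\vartheta_Y=\vartheta^{(d)}(L_Y)$, that is, of the theta series of the genus of $L$. Let $\mathcal C\subseteq\CH^d(X)_\C$ be the span of the cycles $\sum_Yr(L_Y,K)\,Y$, for $K$ positive semidefinite of rank $d$. These cycles have proper support, so their intersection numbers are defined.

\begin{theorem}
\begin{itemize}
\item[(1)] The coefficients of $\Phi_1$ span $\mathcal C$. The coefficients of $\Phi_0$ have intersection number zero with every supersingular component.
\item[(2)] One has $\dim\mathcal C=\dim(\Theta|T)$, and the intersection pairing on $\mathcal C$ is nondegenerate. In particular, a numerically trivial element of $\mathcal C$ is zero in the Chow group.
\end{itemize}
\end{theorem}
\begin{proof}
By Theorem \ref{main} we have $\Phi_1|T=\sum\vartheta_YY$, and $T$ is bijective on $\im T$. By Theorem \ref{converse}, $\deg(\Phi\cdot Y)$ lies in $\im T$. This gives (1).

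Let $\Theta'$ be the smallest subspace of $\mathcal M$ with $\sum\vartheta_YY\in\Theta'\otimes\CH^d(X)_\C$. Then $\dim\Theta'=\dim\mathcal C$. Corollary \ref{square} and Theorem \ref{main} give
\[
\Theta|T^2\subseteq\Theta'\subseteq\Theta\cap\im T.
\]
The outer terms are equal, because $T$ is diagonalizable and $T^2$ preserves $\Theta$. This gives the dimension.

For $\lambda\in\mathcal M^*$ put $c_\lambda=\sum\lambda(\vartheta_Y)Y$. These elements exhaust $\mathcal C$, and $c_\lambda=0$ if and only if $\lambda$ kills $\Theta'=\Theta|T^2$. By Corollary \ref{square},
\[
\deg(c_\lambda\cdot c_{\lambda'})=\sum_Y\lambda(\vartheta_Y|T^2)\,\lambda'(\vartheta_Y).
\]
The form $\sum_Y\lambda(\vartheta_Y)\lambda'(\vartheta_Y)$ on $\Theta^*$ is nondegenerate, since the $\vartheta_Y$ span $\Theta$ and have real coefficients. So if $c_\lambda$ is orthogonal to $\mathcal C$, then $\lambda$ kills $\Theta|T^2$, and $c_\lambda=0$.
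\end{proof}

\end{document}
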